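\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{Rem}[thm]{Remark}

\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Cat}{Cat}
\DeclareMathOperator{\Conn}{Conn}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Bord}{Bord}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}\newcommand{\cL}{\mathcal L}
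\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}\newcommand{\cT}{\mathcal T}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}\newcommand{\PP}{\mathbb P}
\newcommand{\EM}{\mathsf K}\newcommand{\one}{\mathbf 1}

\title{A Secondary Riemann--Roch Theorem for Phantom dg Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
To a smooth proper dg algebra with vanishing Hochschild homology, over a field of characteristic zero, we attach an absolute differential form. On phantoms, this form is additive in semiorthogonal decompositions. We prove a Riemann--Roch formula for its residues. For Krah's phantom, it is the logarithmic derivative of an explicit non-constant rational function. Hence the Grothendieck group of complex phantoms has uncountable rank.
\end{abstract}

\maketitle

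\section{Introduction}

The Riemann--Roch theorem of D.~Shklyarov \cite{Shk} and its Lefschetz form, due to F.~Petit \cite{Pet}, compute Euler characteristics and traces over a smooth proper dg algebra from its Hochschild homology. There are non-zero algebras for which every term of these formulas vanishes. The first such \emph{phantoms} were found by S.~Gorchinskiy and D.~Orlov \cite{GO} and by C.~B\"ohning, H.-C.~Graf von Bothmer, L.~Katzarkov and P.~Sosna \cite{BBKS}. Later, J.~Krah \cite{Kr} found one on the blow-up of the plane at ten general points. The noncommutative motive of Krah's phantom is zero, so every additive invariant, in the usual functorial sense, vanishes on it. The standard tool for studying phantoms is Hochschild cohomology \cite{Kuz}, which is not additive in semiorthogonal decompositions.

In topology and in complex geometry, the vanishing of a homology theory makes room for a secondary invariant, the Reidemeister or Ray--Singer torsion. In this paper we construct an invariant of this kind for dg algebras. We show that it is additive on phantoms and that it is not zero.

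For a $\Q$-algebra $R$, write $\Omega_R$ for $\Omega^1_{R/\Q}$. For a complex $M$ with cohomology of finite total length, set $\ell(M)=\sum_q(-1)^q\operatorname{length}H^q(M)$. We prove the following.

\begin{mainthm}
Let $K$ be a field of characteristic zero. To each smooth proper dg category $\cP$ over $K$ with $\HH(\cP)=0$ one can attach a form $\omega(\cP)\in\Omega_K$. It is Morita invariant, commutes with field extensions, and has the following properties.
\begin{enumerate}[(i)]
\item If a phantom $\cP$ has a semiorthogonal decomposition $\langle\cP_1,\cP_2\rangle$, then $\omega(\cP)=\omega(\cP_1)+\omega(\cP_2)$.
\item For every smooth proper $\cB$, one has $\omega(\cP\otimes\cB)=\chi(\HH(\cB))\,\omega(\cP)$.
\item Let $R\supset\Q$ be a discrete valuation ring with uniformizer $t$ and fraction field $K$, and let $\cC$ be smooth and proper over $R$. Let $F_1,\dots,F_n\in\cC$ be objects whose Hochschild classes give an isomorphism $R^n\simeq\HH(\cC)$. Assume that over $K$ they form an exceptional collection whose orthogonal is a phantom $\cP$. Put $C_{ij}=\chi(F_i,F_j)$. Then, modulo the image of $\Omega_R$,
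\[
\omega(\cP)\equiv\Big(\sum_{i\ge j}(C^{-1})_{ji}\ \ell\big(\overline{\RHom}(F_i,F_j)\big)\Big)\frac{dt}{t}.
\]
Here the bar means that for $i=j$ we take the cone of the unit $R\to\RHom(F_i,F_i)$.
\item For Krah's phantom, $\omega(\cP)=\dlog\tau$, where $\tau$ is the non-constant rational function \eqref{tau} of the ten points.
\end{enumerate}
\end{mainthm}

Let $\mathrm{Ph}(K)$ be the abelian group generated by the phantoms over $K$, with the relations given by their semiorthogonal decompositions. We deduce that the image of $\omega\colon\mathrm{Ph}(\C)\to\Omega_\C$ contains $\dlog\C^\times\simeq\C^\times/\overline\Q^\times$. Formula (iii) also gives a numerical obstruction to the fullness of an exceptional collection in a family. In particular, it proves that Krah's collection is not full without using Hochschild cohomology.

The construction starts from the interpretation, due to D.~Ben-Zvi and D.~Nadler \cite{BZN}, of the Lefschetz formula as a symmetry of the invariant of a torus. The framed mapping class group of the torus is the braid group on three strands \cite{AFH}. As noted in \cite[\S6]{HSS}, the cobordism hypothesis makes the secondary Chern character of B.~To\"en and G.~Vezzosi \cite{TV} invariant under this group. In its abelianization, a full rotation equals twelve Dehn twists up to sign. When Hochschild homology vanishes, both sides of this relation are trivialized, and $\omega$ measures the discrepancy. The same relation underlies the $1/12$-axiom of genus one field theory \cite{LS}. The closest relatives of $\omega$ that we know are the genus one invariants of Calabi--Yau categories (see \cite{ST}), which are built from a non-zero Hochschild homology.

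We take the cobordism hypothesis in dimension two, stated as Theorem~\ref{CH}, from J.~Lurie \cite{Lur}, where its proof is given as a detailed outline; see also \cite{GP}.

Our invariant does not decide whether a phantom can have a non-zero class in the Grothendieck ring of \emph{all} smooth proper dg categories \cite{BLL}. Krah's phantom has class zero in that ring, so $\omega$ does not extend to it.

\section{Conventions}

Rings $R$ are commutative $\Q$-algebras with connected spectrum, and $K$ denotes a field of characteristic zero. All functors are derived.

For a commutative dg algebra $T$, a \emph{category over $T$} means a category $\Perf(A)$ with $A$ a smooth proper dg $T$-algebra. These categories form a symmetric monoidal $(\infty,2)$-category $\Cat(T)$ in which every object has a dual and every $1$-morphism has both adjoints. We write $\HH(\cA)$ for Hochschild homology relative to the base. The Serre functor $S_\cA$ satisfies $\RHom(X,S_\cA Y)\simeq\RHom(Y,X)^\vee$. The rank of a perfect complex $M$ is $\chi(M)$, and $\chi(\cA)=\chi(\HH(\cA))$.

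Let $N$ be a $\Q$-vector space and $\EM(N,i)$ its Eilenberg--MacLane spaces. A loop in $\EM(N,2)$ is the same thing as an $N$-torsor, whose points are the null-homotopies of the loop up to homotopy. Torsors can be added and multiplied by rational numbers.

For an invertible $R$-module $\Theta$, we write $\Conn(\Theta)$ for the $\Omega_R$-torsor of connections on $\Theta$. This construction takes tensor products to sums. We use the determinant of perfect complexes of \cite{KM}. The determinant of an acyclic complex has a canonical generator. If $R$ is a discrete valuation ring with fraction field $K$ and $M_K$ is acyclic, the canonical generator of $\det M_K$ has valuation $\ell(M)$.

The word \emph{natural} always includes compatibility with base change along ring homomorphisms.

\section{Smooth proper categories and their traces}

\subsection{Gluing and phantoms}

We first collect what we need about semiorthogonal decompositions; see \cite{Or}. Two categories $\cA$ and $\cB$ can be glued along a perfect bimodule $M\in\cA\otimes\cB^{\mathrm{op}}$. The result is smooth and proper and has a semiorthogonal decomposition $\langle\cA,\cB\rangle$. Every semiorthogonal decomposition arises in this way, and $M=0$ gives $\cA\times\cB$. Both $K_0$ and $\HH$ are additive in such decompositions.

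A sequence $F=(F_1,\dots,F_n)$ in a category $\cC$ over $R$ is \emph{exceptional} if $\RHom(F_i,F_i)=R$ and $\RHom(F_i,F_j)=0$ for $i>j$. Then $\cC=\langle F^\perp,\langle F\rangle\rangle$, and $F$ is \emph{full} if $F^\perp=0$.

\begin{defi}
A category $\cP$ over $K$ is a \emph{phantom} if $K_0(\cP\otimes\cB)=0$ for every category $\cB$ over $K$. We allow $\cP=0$.
\end{defi}

These are the universal phantoms of \cite{GO}. Taking $\cB=\cP^{\mathrm{op}}$ shows that the diagonal bimodule has class zero. Hence $\HH(\cP)=0$, and $\cP$ remains a phantom over every extension of $K$. The semiorthogonal components of a phantom are phantoms.

\begin{lem}\label{samelength}
Let $\cC$ be a category over a local ring $R$ with a full exceptional collection of length $n$. Let $F_1,\dots,F_n$ be objects with $\det(\chi(F_i,F_j))=\pm1$. Then their Hochschild classes give an isomorphism $R^n\simeq\HH(\cC)$. If moreover $R$ is a field and $F$ is exceptional, then $F^\perp$ is a phantom.
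\end{lem}

\begin{proof}
Let $P$ be the integer matrix expressing the classes of the $F_i$ in the basis of $K_0(\cC)=\Z^n$ given by the full collection. Comparing Gram determinants gives $\det P=\pm1$. The maps $R^n\to\HH(\cC)=R^n$ and $K_0(\cB)^n\to K_0(\cC\otimes\cB)=K_0(\cB)^n$ induced by $F$ both have matrix $P$. So they are isomorphisms.
\end{proof}

Let $M$ and $M'$ be objects of a category $\cA$ over $K$. We say that $M$ \emph{degenerates} to $M'$ if some object of $\cA\otimes K[x]$ restricts to $M'$ at $x=0$ and to $M\otimes K[x^{\pm1}]$ over $K[x^{\pm1}]$.

\begin{lem}\label{degeneration}
Two objects with the same class in $K_0(\cA)$ are linked by a finite zigzag of degenerations.
\end{lem}

\begin{proof}
Let $M_1\to M\to M_2\xrightarrow{e}M_1[1]$ be a distinguished triangle. The fiber of $xe$ is a degeneration of $M$ to $M_1\oplus M_2$. In particular, $0$ degenerates to $M\oplus M[1]$. The equivalence relation generated by degenerations is compatible with direct sums. Its classes therefore form a group, and the map sending an object to its class factors through $K_0(\cA)$.
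\end{proof}

\subsection{Traces along the universal derivation}

In this subsection we record how Hochschild homology varies to first order over $\Q$.

Fix $R$ and put $\Omega=\Omega_R$. Let $T=R\oplus\Omega[2]$ be the trivial square-zero extension. Its underlying space is $R\times\EM(\Omega,2)$. The space of $\Q$-algebra sections of $T\to R$ is $\mathrm{Map}_R(\mathbb L_{R/\Q},\Omega[2])$. At the trivial section, its second homotopy group is $\mathrm{Der}_\Q(R,\Omega)$ and its higher homotopy groups vanish. Thus the derivation $d\colon R\to\Omega$ defines a pointed map
\[
u\colon B=\EM(\Z,2)\longrightarrow\{\text{sections of }T\to R\},
\]
uniquely up to a contractible choice and naturally in $R$.

If $\cA$ is a category over $R$, then $b\mapsto u(b)^*\cA$ is a local system $\widetilde\cA$ on $B$ of categories over $T$. Its base change along $T\to R$ is constant. The same applies to functors and to perfect complexes.

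For a free loop $\gamma\in\cL B$, let $\cH(\cA)_\gamma\in\Perf(T)$ be the categorical trace of the monodromy of $\widetilde\cA$ along $\gamma$. Categorical traces are invariant under rotation of loops, symmetric monoidal, functorial for functors with a right adjoint, and additive \cite[\S\S2--3]{HSS}. We thus obtain a symmetric monoidal functor
\[
\cH\colon\Cat(R)\longrightarrow\{\text{local systems of perfect $T$-modules on }(\cL B)_{hS^1}\}
\]
which takes products to direct sums.

Each stalk of $\cH(\cA)\otimes_TR$ is $\HH(\cA)$. Since $T\to R$ is a square-zero extension, a functor induces an isomorphism on $\cH$ as soon as it does on $\HH$. In particular, $\HH(\cA)=0$ implies $\cH(\cA)=0$.

Let $\Lambda\subset\C$ be a lattice. Consider the disc centered at $0$ whose radius is a quarter of the length of a shortest vector. Collapsing its complement and rescaling gives
\[
f_\Lambda\colon\C/\Lambda\longrightarrow S^2\subset B .
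\]
For $\Lambda_0=\Z+\Z i$, the restrictions of $f_{\Lambda_0}$ to the horizontal circles form a loop in $\cL B$, based at the constant loop. Let $V(\cA)$ be the pullback of $\cH(\cA)$ along this loop. It is a local system on a circle, and $V(\Perf(R))$ is the constant system $\one$ with fiber $T$.

For any local system $V$ of perfect $T$-modules on a circle, let $z(V)\in\EM(\Omega,2)$ be the second component of the trace of its monodromy. An automorphism $\varphi$ of $V$ is a loop in the space of such local systems. Its image under $z$ is an $\Omega$-torsor, which we denote by $L(V,\varphi)$. This torsor is invariant under conjugation of $\varphi$ by isomorphisms. It takes compositions and direct sums to sums.

A square matrix $M=(M_{ij})$ of perfect $R$-modules is an endofunctor of $\Perf(R)^n$. So it induces an endomorphism $V(M)$ of $\one^n$.

\begin{lem}\label{matrix}
There is a universal sign $\varepsilon$ with the following property. If the matrix $C=(\chi(M_{ij}))$ is invertible, then $V(M)$ is invertible, and there is a natural isomorphism
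\[
L(\one^n,V(M))\simeq\varepsilon\sum_{i,j}(C^{-1})_{ji}\Conn(\det M_{ij}).
\]
It is compatible with block sums of matrices.
\end{lem}

\begin{proof}
First let $M$ be a single perfect complex. Then $V(M)$ is the loop in $T$ formed by the traces of the monodromies of $\widetilde M$ along the horizontal circles.

The deformations of $M$ to $T$ form the space $\mathrm{Map}(M,M\otimes\Omega[3])$. The restriction of $\widetilde M$ to $S^2$ is a point of its double loop space $\mathrm{Map}(M,M\otimes\Omega[1])$. This point is the Atiyah class of $M$ \cite[Appendix A]{STV}. The trace of the Atiyah class is the Atiyah class of $\det M$, that is, the torsor $\Conn(\det M)$. Hence the components of $V(M)$ are $\chi(M)$ and, up to a universal sign, $\Conn(\det M)$.

For a matrix we get $V(M)=C(1+C^{-1}G)$, where $G\in\EM(\Mat_n(\Omega),1)$ has entries $\pm\Conn(\det M_{ij})$. The torsor $L(\one^n,C)$ is canonically trivial, since $C$ is defined over $\Q$.

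It remains to identify the pointed map
\[
\EM(\Mat_n(\Omega),1)\to\EM(\Omega,1),\qquad G\mapsto L(\one^n,1+G).
\]
Such a map is determined, up to a contractible choice, by its effect on $\pi_1$. The torus in $B\!\GL_n(T)$ defined by $1+G$ factors through a $2$-sphere. To compute $L$, one exchanges the two coordinates of this sphere and applies the trace $\GL_n(T)\to T$. The effect on $\pi_1$ is therefore the matrix trace, up to a universal sign.
\end{proof}

\subsection{Framed surfaces}

Let $\Bord(B)$ be the symmetric monoidal $(\infty,2)$-category of $2$-framed bordisms with a map to $B$. We use the following form of the cobordism hypothesis. For its second assertion, see also \cite[\S1.3]{DSS}.

\begin{thm}[{\cite[Theorems 2.4.6 and 2.4.18, and \S4.2]{Lur}}]\label{CH}
Let $\mathbf C$ be a symmetric monoidal $(\infty,2)$-category in which objects have duals and $1$-morphisms have both adjoints. Evaluation on points identifies the space of symmetric monoidal functors $\Bord(B)\to\mathbf C$ with the space of local systems on $B$ of objects of $\mathbf C$. Under this identification, rotating all framings through one full turn, in the appropriate direction, gives the Serre automorphism of the local system.
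\end{thm}

Let $Z_\cA$ be the functor attached to $\widetilde\cA$. It sends a closed framed surface with a map to $B$ to a point of $R\times\EM(\Omega,2)$, continuously in families. The theorem has three consequences.

\begin{enumerate}[(Z1)]
\item $Z_\cA$ is natural, and $Z_{\cA\otimes\cB}\simeq Z_\cA\otimes Z_\cB$.
\item Let $\Sigma\to S^1$ be a principal circle bundle with a map to $B$, framed by its vertical and horizontal directions. It defines a loop in $(\cL B)_{hS^1}$. Then $Z_\cA(\Sigma)$ is the trace of the monodromy of $\cH(\cA)$ along this loop, compatibly with families. Indeed, $\cH(\cA)$ is the value of $Z_\cA$ on circles, $\Sigma$ is the trace of a cylinder, and $Z_\cA$ preserves traces.
\item Rotating the framing of a surface has the same effect on $Z_\cA$ as moving $\widetilde\cA$ around the loop defined by the Serre functor $S_\cA$ or its inverse.
\end{enumerate}

\section{The secondary class}

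\subsection{Construction}

In this subsection we evaluate $Z_\cA$ on the family of all flat tori.

Let $\cN$ be the space of lattices in $\C$. The Weierstrass invariants identify it with the complement of the curve $g_2^3=27g_3^2$ in $\C^2$. So it has the homotopy type of the complement of the trefoil knot. Hence $H_2(\cN)=0$, and the discriminant $\cN\to\C^\times$ induces an isomorphism $H_1(\cN)\simeq\Z$. Consider the two loops
\[
\alpha\colon s\mapsto\Z+\Z(s+i),\qquad \rho\colon s\mapsto e^{2\pi is}\Lambda_0\qquad(0\le s\le1).
\]
The discriminant has weight $12$ and a simple zero at the cusp. Its winding numbers along $\alpha$ and $\rho$ are therefore $1$ and $-12$, and
\begin{equation}\label{twelve}
[\rho]+12[\alpha]=0\quad\text{in }H_1(\cN).
\end{equation}

Give $\C/\Lambda$ its translation invariant framing and the map $f_\Lambda$. Then $Z_\cA$ defines a map $\cN\to R\times\EM(\Omega,2)$. By (Z2), its first component is the constant $\chi(\cA)$. Call its second component $z_\cA$. Let $L_\alpha(\cA)$ and $L_\rho(\cA)$ be the torsors given by the loops $z_\cA\circ\alpha$ and $z_\cA\circ\rho$, and set
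\[
L(\cA)=L_\rho(\cA)+12L_\alpha(\cA).
\]
Since $H^2(\cN,\Omega)=0$, the map $z_\cA$ has a null-homotopy, which gives a point of $L(\cA)$. Two null-homotopies differ by a homomorphism $H_1(\cN)\to\Omega$. By \eqref{twelve}, they give the same point.

\begin{defi}
We denote this natural point by $c(\cA)\in L(\cA)$.
\end{defi}

The point $c(\cA)$ uses the whole of $Z_\cA$, but the torsor that contains it is determined by linear data.

\begin{lem}\label{linear}
\begin{enumerate}[(i)]
\item The torsor $L_\alpha(\cA)$ depends only on the local system $\cH(\cA)$, additively in direct sums. An isomorphism of $\cH(\cA)$ with the constant system $T^n$ trivializes it.
\item There is a natural isomorphism $L_\rho(\cA)\simeq\varepsilon'L(V(\cA),V(S_\cA))$, where $\varepsilon'$ is a universal sign.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Along $\alpha$, the imaginary part makes the tori into a family of principal circle bundles over $\mathbb R/\Z$. Apply (Z2). For the constant system, the trace of the monodromy is the constant $n$.

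(ii) Multiplication by $e^{2\pi is}$ identifies $\C/\Lambda_0$ with $\C/e^{2\pi is}\Lambda_0$. In this way $\rho$ becomes a loop on the fixed torus $\C/\Lambda_0$. Along it, the framing makes one full turn and the map to $B$ is rotated inside the disc.

The rotation of the map is a loop in the space of maps $(D^2,\partial D^2)\to(B,*)$. This space is homotopy discrete, so that loop is canonically trivial. Only the rotation of the framing remains, and we conclude by (Z3) and (Z2).
\end{proof}

If $\HH(\cP)=0$, then $\cH(\cP)=0$, and Lemma \ref{linear} identifies $L(\cP)$ with $\Omega$.

\begin{defi}\label{omega}
Put $\nu=-\varepsilon\varepsilon'/2$. For a category $\cP$ over $R$ with $\HH(\cP)=0$, the \emph{secondary class} of $\cP$ is
\[
\omega(\cP)=\nu\,c(\cP)\in\Omega_R .
\]
\end{defi}

It is invariant under equivalences and commutes with base change.

\subsection{Tensor products and direct products}

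\begin{prop}\label{tensor}
If $\HH(\cP)=0$, then $\omega(\cP\otimes\cB)=\chi(\cB)\,\omega(\cP)$ for every category $\cB$.
\end{prop}

\begin{proof}
On $\cN$, the map $Z_\cP$ takes values in the ideal $\Omega[2]$, on which $T$ acts through $R$. By (Z1), we have $z_{\cP\otimes\cB}\simeq\chi(\cB)z_\cP$. Along $\alpha$ and $\rho$, this homotopy expresses the multiplicativity of the trace on $\cH(\cP)\otimes\cH(\cB)$. So it respects the trivializations given by $\cH(\cP)=0$.
\end{proof}

We have $\cH(\cA\times\cB)=\cH(\cA)\oplus\cH(\cB)$ and $S_{\cA\times\cB}=S_\cA\times S_\cB$. Lemma \ref{linear} therefore gives a natural isomorphism
\begin{equation}\label{sumiso}
L(\cA\times\cB)\simeq L(\cA)+L(\cB).
\end{equation}

\begin{prop}\label{product}
Under \eqref{sumiso}, one has $c(\cA\times\cB)=c(\cA)+c(\cB)$.
\end{prop}

\begin{proof}
Let $\delta(\cA,\cB)\in\Omega$ be the difference of the two sides. For integers $a,b\ge0$, put $p(a,b)=\delta(\cA^a,\cB^b)$. The zero category is defined over $\Q$ and $\Omega_\Q=0$, so $c(0)=0$. Hence $p(a,0)=p(0,b)=0$. It suffices to show that $p$ is a homogeneous polynomial of degree one.

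Let $\mathcal E=\Perf(\Q)^m$. On $\cN$, the map $Z_{\mathcal E}$ takes values in the discrete space $\Q$, and equals $m$. By (Z1), we get an isomorphism $L(\cA\otimes\mathcal E)\simeq mL(\cA)$ that carries $c(\cA\otimes\mathcal E)$ to $m\,c(\cA)$. In terms of Lemma \ref{linear}, it is induced by $\cH(\cA\otimes\mathcal E)=\cH(\cA)\otimes_\Q\Q^m$. So it commutes with \eqref{sumiso}, and $p(ma,mb)=m\,p(a,b)$.

To see that $p$ is a polynomial, we interpolate in $a$ and $b$. Deligne's category $\mathrm{Rep}(S_a)$ \cite{De} is a rigid symmetric monoidal category whose unit has endomorphism ring $\Q[a]$. It contains a commutative separable algebra $O_a$. For each integer $m\ge0$, it has a symmetric monoidal functor to vector spaces sending $a$ to $m$ and $O_a$ to $\Q^m$.

Let $\cT$ be the category of perfect complexes over $\mathrm{Rep}(S_a)\otimes\mathrm{Rep}(S_b)$. Theorem \ref{CH} and the results of \cite{HSS} apply to fully dualizable $\cT\otimes T$-linear categories. Hence $c$ and $\delta$ are defined for fully dualizable $\cT\otimes R$-linear categories, with $\Omega[a,b]$ in place of $\Omega$. They commute with the above specializations.

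Being dualizable and separable, $O_a$ and $O_b$ have fully dualizable categories of perfect modules. The element
\[
\delta\big(\cA\otimes\Perf(O_a),\ \cB\otimes\Perf(O_b)\big)\in\Omega[a,b]
\]
is then a polynomial that takes the value $p(a,b)$ at all non-negative integers.
\end{proof}

\section{A Riemann--Roch formula for the secondary class}

\subsection{A connection on the Cartan line}

In this subsection we make $c(\cC)$ explicit when Hochschild homology has a basis formed by classes of objects.

\begin{defi}
A \emph{basis} of a category $\cC$ over $R$ is a sequence of objects $F=(F_1,\dots,F_n)$ such that
\begin{itemize}
\item their Hochschild classes give an isomorphism $R^n\simeq\HH(\cC)$;
\item the matrix $C=(\chi(F_i,F_j))$ lies in $\GL_n(\Z)$.
\end{itemize}
Its \emph{Cartan line} is
\[
\Theta(F)=\bigotimes_{i,j}\big(\det\RHom(F_i,F_j)\big)^{\otimes(C^{-1})_{ji}} .
\]
\end{defi}

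\begin{thm}\label{connection}
For every basis $F$, the line $\Theta(F)$ has a natural connection $\nabla$ with the following properties.
\begin{enumerate}[(i)]
\item For the union of bases $F'$ of $\cC'$ and $F''$ of $\cC''$ in $\cC'\times\cC''$, it is the tensor product connection on $\Theta(F')\otimes\Theta(F'')$.
\item For the empty basis of a category $\cP$ with $\HH(\cP)=0$, it is $d+\omega(\cP)$.
\end{enumerate}
\end{thm}

\begin{proof}
Put $M_{ij}=\RHom(F_i,F_j)$. Let $p\colon\Perf(R)^n\to\cC$ be the functor defined by $F$, and let $q=(\RHom(F_i,-))_i$ be its right adjoint. The functor $qp$ is the matrix $(M_{ij})$. By Serre duality, $qS_\cC p$ is the matrix $(M_{ji}^\vee)$.

By hypothesis $\cH(p)$ is an isomorphism, so it trivializes $L_\alpha(\cC)$. By Lemma \ref{matrix}, $V(qp)$ is invertible, hence so is $V(q)$. Therefore
\[
V(p)^{-1}\,V(S_\cC)\,V(p)\simeq V(qp)^{-1}\,V(qS_\cC p).
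\]
The rank matrices of $qp$ and $qS_\cC p$ are $C$ and its transpose. Lemmas \ref{linear} and \ref{matrix} give
\begin{align*}
L(\cC)&\simeq\varepsilon\varepsilon'\sum_{i,j}(C^{-1})_{ji}\big(\Conn(\det M_{ij}^\vee)-\Conn(\det M_{ij})\big)\\
&\simeq-2\varepsilon\varepsilon'\Conn(\Theta(F)).
\end{align*}
Thus $\nu L(\cC)\simeq\Conn(\Theta(F))$, and we define $\nabla$ as the image of $\nu\,c(\cC)$.

In a product of categories, all the matrices above are block diagonal. So (i) follows from Proposition \ref{product}. Property (ii) is Definition \ref{omega}.
\end{proof}

Suppose that the basis $F$ is exceptional. Then $C$ and $C^{-1}$ are upper unitriangular, so only the complexes $\RHom(F_i,F_j)$ with $i\ge j$ occur in $\Theta(F)$. Each of them is acyclic or is freely generated by the identity. Hence $\Theta(F)$ has a canonical generator $\theta$. We put
\[
\omega(\cC,F)=\nabla\theta/\theta\in\Omega_R .
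\]
This form is natural and additive in products. For the empty basis, it is $\omega(\cC)$.

\subsection{Additivity}

We now remove gluing bimodules by degenerating them.

\begin{lem}\label{special}
Let $(\cC,F)$ be a category with an exceptional basis over $K[x]$, and let $(\cC_0,F_0)$ be its fiber at $x=0$. Suppose that over $K[x^{\pm1}]$ it is obtained by base change from a pair $(\cC_1,F_1)$ over $K$. Then $\omega(\cC_0,F_0)=\omega(\cC_1,F_1)$.
\end{lem}

\begin{proof}
The map $\Omega_{K[x]}\to\Omega_{K[x^{\pm1}]}$ is injective. By naturality, $\omega(\cC,F)$ is therefore the image of $\omega(\cC_1,F_1)$ in $\Omega_{K[x]}$. Now restrict to $x=0$.
\end{proof}

\begin{thm}\label{additive}
If $\cP=\langle\cP_1,\cP_2\rangle$ is a phantom, then $\omega(\cP)=\omega(\cP_1)+\omega(\cP_2)$.
\end{thm}

\begin{proof}
The gluing bimodule has class zero, since $K_0(\cP_1\otimes\cP_2^{\mathrm{op}})=0$. By Lemma \ref{degeneration}, a zigzag of degenerations links it to $0$. Gluing along each of these degenerations gives a category over $K[x]$ with zero Hochschild homology, to which Lemma \ref{special} applies. Hence $\omega(\cP)=\omega(\cP_1\times\cP_2)$. We conclude by Proposition \ref{product}.
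\end{proof}

\begin{prop}\label{orthogonal}
Let $F$ be an exceptional collection in a category $\cC$ over $K$ such that $\cP=F^\perp$ is a phantom. Then $\omega(\cC,F)=\omega(\cP)$.
\end{prop}

\begin{proof}
The sequence $F$ is a basis in every gluing of $\cP$ and $\langle F\rangle$. As in the previous proof, we may replace the gluing bimodule by $0$. This gives
\[
\omega(\cC,F)=\omega(\cP)+\omega(\langle F\rangle,F),
\]
and we must show that the last term vanishes.

For each $m$, the category $\langle F_1,\dots,F_m\rangle$ is glued from $\langle F_1,\dots,F_{m-1}\rangle$ and $\Perf(K)$ along an object $M_m$ of the former. Call $M_m$ \emph{split} if it is a direct sum of shifts of $F_1,\dots,F_{m-1}$.

Suppose that $M_{m+1},\dots,M_n$ are split. Then any degeneration of $M_m$ extends to a degeneration of the whole pair $(\langle F\rangle,F)$, by performing the later gluings over $K[x]$ along the same direct sums. Since $M_m$ has the same class in $K_0$ as a split object, Lemmas \ref{degeneration} and \ref{special} allow us to make it split as well.

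By descending induction, we may assume that every $M_m$ is split. The pair is then defined over $\Q$, and $\Omega_\Q=0$.
\end{proof}

\subsection{The residue formula}

\begin{thm}\label{RR}
Let $R$ be a discrete valuation ring with uniformizer $t$ and fraction field $K$. Let $F$ be a basis of a category $\cC$ over $R$. Assume that $F$ is exceptional in $\cC_K$ and that its orthogonal $\cP\subset\cC_K$ is a phantom. Set
\[
r(F)=\sum_{i\ge j}(C^{-1})_{ji}\ \ell\big(\overline{\RHom}(F_i,F_j)\big).
\]
Then $\omega(\cP)-r(F)\,dt/t$ lies in the image of $\Omega_R$.
\end{thm}

\begin{proof}
For $i\ge j$, the canonical generator of $\det\RHom(F_i,F_j)_K$ has valuation $\ell(\overline{\RHom}(F_i,F_j))$. Hence $\theta=t^{r(F)}\theta_0$, where $\theta_0$ generates $\Theta(F)$ over $R$. By Proposition \ref{orthogonal},
\[
\omega(\cP)=\frac{\nabla\theta}{\theta}=r(F)\frac{dt}{t}+\frac{\nabla\theta_0}{\theta_0}.
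\]
The last term comes from $\Omega_R$, because $\nabla$ is defined over $R$.
\end{proof}

\begin{cor}\label{full}
Let $R$ be the local ring of a smooth $\Q$-variety at a point of codimension one. Let $F$ be a basis of a category over $R$. If $F$ is a full exceptional collection over the fraction field, then $r(F)=0$.
\end{cor}

\begin{proof}
Here $\cP=0$, and $dt/t$ does not lie in $\Omega_R$.
\end{proof}

\section{The secondary class of Krah's phantom}

\subsection{The collection}

We recall the construction of \cite{Kr}. Let $U\subset(\PP^2_\Q)^{10}$ be the variety of ten distinct points and let $K=\Q(U)$. Let $\cX\to U$ be the family of blow-ups of the plane at these points.

Write $h$ for the class of a line, $e_1,\dots,e_{10}$ for the exceptional classes, and $e=\sum e_i$. The canonical class is $\kappa=-3h+e$, and $\kappa^2=-1$. The line bundles with classes
\[
(D_1,\dots,D_{13})=(0,e_1,\dots,e_{10},h,2h)
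\]
form a full exceptional collection relative to $U$. The map
\[
\iota(D)=-D-2(D\cdot\kappa)\kappa
\]
is an isometry that fixes $\kappa$. By Riemann--Roch, the objects $F_i=\cO(\iota(D_i))$ have the same Gram matrix $C$ as the $\cO(D_i)$. By Lemma \ref{samelength}, they form a basis over every affine open subset of $U$.

For $i>j$, put $D=D_i-D_j$ and $d=-D\cdot\kappa$. Then $\cO(-D)$ is acyclic on every fiber, $C_{ji}=d$, and
\[
\RHom(F_i,F_j)=\RG(\cO(D-2d\kappa)).
\]
The following table lists these classes and the entries of $C^{-1}$.
\[
\begin{array}{c|c|c|c}
(D_j,D_i)&d&D-2d\kappa&(C^{-1})_{ji}\\ \hline
(e_a,e_b)&0&e_b-e_a&0\\
(0,e_a)&1&6h-2e+e_a&-1\\
(e_a,h)&2&13h-4e-e_a&-2\\
(h,2h)&3&19h-6e&-3\\
(0,h)&3&19h-6e&-3+20=17\\
(e_a,2h)&5&32h-10e-e_a&-5+6=1\\
(0,2h)&6&38h-12e&-6+50+9-60=-7
\end{array}
\]

\subsection{Ten points on a cubic}

In this subsection we compute the lengths that enter Theorem \ref{RR}. Specializing the points to a cubic, and using the rank two Atiyah bundle on it, is a technique that appears in the work of I.~Petrakiev \cite{Pe} on plane interpolation.

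Let $R$ be the local ring of $U$ at the generic point of the divisor of configurations lying on a smooth cubic. Let $t$ be a uniformizer and $X_0$ the special fiber of $\cX_R$. The strict transform $Y\subset X_0$ of the cubic has class $-\kappa$. The ten points are independent generic points of the cubic. So no non-zero combination of $h$ and the $e_i$ restricts to a torsion line bundle on $Y$.

Let $I$ be the ideal of $Y$ in $\cX_R$ and let $W=I/I^2$. There is an exact sequence
\begin{equation}\label{conormal}
0\to\cO_Y\xrightarrow{\ t\ }W\to\cO_Y(\kappa)\to0,
\end{equation}
and $\cO_Y(\kappa)$ has degree one.

\begin{lem}\label{atiyah}
Over an algebraic closure of the residue field, $\Sym^{2d}W$ is a direct sum of line bundles $\cO_Y(d\kappa)\otimes\eta$ with $\eta^{\otimes2}\simeq\cO_Y$.
\end{lem}

\begin{proof}
A splitting of \eqref{conormal} would give a flat lifting of $Y$ to $R/t^2$. Since $H^1(X_0,\cO)=0$, this lifting would be an anticanonical divisor. The $10\times10$ determinant that evaluates cubic forms at the ten points would then vanish modulo $t^2$. But as a function of the tenth point, this determinant is the equation of the cubic through the other nine. So it has valuation one.

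Thus \eqref{conormal} does not split, and $W$ is indecomposable of rank two and degree one. By \cite{At}, $W\otimes W^\vee$ is the sum of the four line bundles of order dividing two. Since $W^\vee\simeq W(-\kappa)$, the bundle $W^{\otimes2d}$ is a direct sum of line bundles of the stated form. So is its direct summand $\Sym^{2d}W$.
\end{proof}

\begin{prop}\label{length}
Let $D=D_i-D_j$ with $i>j$, and let $M=\cO(D-2d\kappa)$. Then $\RG(\cX_R,M)$ has cohomology of finite length, and
\[
\ell\big(\RG(\cX_R,M)\big)=-\frac{d(d+1)(2d+1)}{3}.
\]
\end{prop}

\begin{proof}
Let $\pi\colon\cX'\to\cX_R$ be the blow-up of $Y$, with exceptional divisor $E$. The special fiber $X_0'$ of $\cX'$ is the reduced union of $E$ and a copy of $X_0$, which meet along $Y$. Put $M'=\pi^*M(-2dE)$. Its restriction to $X_0$ is $\cO(D)$, so there is an exact sequence
\[
0\to\cO_{X_0}(D+\kappa)\to M'|_{X_0'}\to M'|_E\to0 .
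\]
The first term is acyclic, being Serre dual to $\cO_{X_0}(-D)$. The last term has the cohomology of $M|_Y\otimes\Sym^{2d}W$. By Lemma \ref{atiyah}, this bundle is geometrically a sum of line bundles $\cO_Y(D-d\kappa)\otimes\eta$. These have degree zero, and they are non-trivial because $D\ne d\kappa$. So they are acyclic.

By Nakayama's lemma, $\RG(\cX',M')=0$. Since $\mathrm R\pi_*M'=M\otimes I^{2d}$, we obtain
\[
\RG(\cX_R,M)\simeq\RG(\cX_R,M\otimes\cO/I^{2d}).
\]
The sheaf on the right is filtered by the bundles $M|_Y\otimes\Sym^mW$ for $0\le m<2d$. The degree of $M|_Y$ is $-d$, and $\Sym^mW$ has rank $m+1$ and slope $m/2$. Riemann--Roch on $Y$ gives
\[
\ell\big(\RG(\cX_R,M)\big)=\sum_{m=0}^{2d-1}(m+1)\Big(\frac m2-d\Big)=-\frac{d(d+1)(2d+1)}{3}.\qedhere
\]
\end{proof}

In particular, we recover Krah's result that $F$ is exceptional on the generic fiber $\cX_K$. By Lemma \ref{samelength}, its orthogonal $\cP_{\mathrm{Kr}}\subset\Perf(\cX_K)$ is a phantom.

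\subsection{The value of the secondary class}

Consider a class $nh-\sum m_ie_i$ in the table with $d>0$. Vanishing to order $m_i$ at the ten points imposes exactly as many linear conditions as there are monomials of degree $n$. Denote the determinant of this square system by $\Delta_n$, or by $\Delta_{n,a}$ when the class depends on the index $a$. It is a multihomogeneous polynomial in the ten points, defined up to a constant. Set
\begin{equation}\label{tau}
\tau=\frac{\Delta_{38}^{7}}{\Delta_{19}^{14}}\ \prod_{a=1}^{10}\frac{\Delta_{6,a}\,\Delta_{13,a}^{2}}{\Delta_{32,a}} .
\end{equation}

\begin{thm}\label{krah}
The expression $\tau$ is a rational function on $U$. It has a zero of order two along the divisor of configurations lying on a smooth cubic, and
\[
\omega(\cP_{\mathrm{Kr}})=\dlog\tau\neq0 .
\]
\end{thm}

\begin{proof}
By naturality, the connections of Theorem \ref{connection} on the affine open subsets of $U$ glue to a connection $\nabla$ on the line bundle $\Theta(F)$. The complement of $U$ in $(\PP^2)^{10}$ has codimension two, so $\Theta(F)$ and $\nabla$ extend to $(\PP^2)^{10}$. A line bundle with a connection on this variety has multidegree zero, and there are no non-zero global $1$-forms. Hence $(\Theta(F),\nabla)\simeq(\cO,d)$.

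For a class in the table with $d>0$, the complex $\RG(\cO(nh-\sum m_ie_i))$ is the map from forms of degree $n$ to their jets at the ten points, placed in degrees $0$ and $1$. The canonical generator of its determinant over $K$ is the inverse of the corresponding $\Delta$. Reading the exponents from the table, we see that $\theta$ is identified with a constant multiple of $\tau$. So $\tau$ is a rational function, and $\omega(\cP_{\mathrm{Kr}})=\dlog\tau$ by Proposition \ref{orthogonal}.

For $d=1,2,3,5,6$, the lengths in Proposition \ref{length} are $-2$, $-10$, $-28$, $-110$, $-182$. The order of $\tau$ along the divisor is therefore
\[
r(F)=10\cdot2+20\cdot10-14\cdot28-10\cdot110+7\cdot182=2 .\qedhere
\]
\end{proof}

Theorem \ref{additive}, Proposition \ref{tensor}, Theorem \ref{RR} and Theorem \ref{krah} together prove the theorem of the introduction.

\begin{cor}
The image of $\omega\colon\mathrm{Ph}(\C)\to\Omega_\C$ contains $\dlog\C^\times$. In particular, $\mathrm{Ph}(\C)$ has uncountable rank.
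\end{cor}

\begin{proof}
The function $\tau$ is not constant. So for every transcendental $y\in\C$, there is an embedding $K\to\C$ that sends $\tau$ to $y$. The corresponding base change of $\cP_{\mathrm{Kr}}$ has secondary class $\dlog y$. Finally, the kernel of $\dlog$ on $\C^\times$ is the countable group $\overline\Q^\times$.
\end{proof}

\begin{cor}
Let $\cP$ be the base change of $\cP_{\mathrm{Kr}}$ along an embedding $K\to\C$. Consider the subgroup of $\mathrm{Ph}(\C)$ generated by the phantoms defined over $\overline\Q$ and by those of the form $\cA\otimes\cB$ with $\HH(\cA)=\HH(\cB)=0$. Then no non-zero multiple of the class of $\cP$ lies in this subgroup. In particular, $\cP$ has no semiorthogonal decomposition into phantoms of these two kinds.
\end{cor}

\begin{proof}
The secondary class vanishes on the first kind because $\Omega_{\overline\Q}=0$. It vanishes on the second kind by Proposition \ref{tensor}. It does not vanish on $\cP$, by Theorem \ref{krah}.
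\end{proof}

\begin{Rem}
The phantoms constructed in \cite{GO} are tensor products of two categories with zero Hochschild homology. So their secondary class is zero.
\end{Rem}

\end{document}
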